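\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbf I}
\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title[Measure rigidity in higher entropy rank]
{Rigidity of positive entropy measures for commuting automorphisms of
infinite-dimensional compact groups}
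\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove positive entropy measure rigidity for algebraic $\Z^d$-actions of higher
entropy rank on connected groups. If a totally irreducible action without neutral
elements has entropy rank $k$, $2\le k<d$, then an ergodic invariant measure is either
Haar or has zero entropy for every $\Z^k$-subaction. This extends the theorems of
Rudolph, Johnson and Einsiedler--Lindenstrauss, which concern $k=1$. A structure
theorem for invariant measures and a disjointness theorem follow.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns actions of $\Z^d$ by automorphisms of compact connected abelian
groups. When such an action is mixing and has zero entropy, its invariant measures are
expected to be scarce. The model is Furstenberg's question about measures on the circle
invariant under $\times2$ and $\times3$. For measures of positive entropy it was
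answered by Rudolph and Johnson \cite{R,J}. Katok and Spatzier found a geometric
approach which works in higher dimension \cite{KS}, and Kalinin and Spatzier developed
it for general homogeneous spaces \cite{KaS}. Einsiedler and Lindenstrauss then
classified the measures of positive entropy on tori and solenoids \cite{EL1,EL2}.

Finite-dimensional groups are only the first case of the problem. An algebraic
$\Z^d$-action is governed by a variety $V\subset(\C^*)^d$ \cite{S}, and tori and
solenoids correspond to finite $V$. In general entropy is carried by the subactions of
rank $k=\dim V+1$, the entropy rank \cite{ELMW}. The measure rigidity problem asks
whether positive entropy of such a subaction forces an ergodic measure to be Haar. For
$k\ge2$ the closest earlier results are the isomorphism rigidity theorems of Einsiedler
and Ward \cite{EW1} and of Bhattacharya \cite{B} on connected groups, and the work
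\cite{E,EW2} on zero-dimensional groups, where measure rigidity requires additional
conditions. To our knowledge the problem has been open on connected groups for every
$k\ge2$, even for the action generated by the shifts and by multiplication by $2$ on
\begin{equation}\label{example}
\{x\in\T^{\Z^2}: x_{i,j}+x_{i+1,j}+x_{i,j+1}=0\text{ for all }i,j\}.
\end{equation}

We solve this problem, in every entropy rank, for totally irreducible actions in which
each nontrivial element has a nonzero archimedean Lyapunov exponent. The measure is
only assumed to be ergodic for the whole action. For instance, Haar measure is the only
ergodic measure in the above example for which the shift has positive entropy. The
theorem also holds relative to an arbitrary factor, and this gives results on joinings.
We obtain no information about measures of zero entropy.

Section 2 contains the background and Section 3 the statements. The proof occupies
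Sections 4--6. Its main idea is that of \cite{KS,KaS}. Singular elements act
isometrically on a coarse Lyapunov foliation, and moving by them shows that a
displacement between two typical points of a leaf is a symmetry of the measure. As in
\cite{KaS}, the Pinsker algebra makes up for the missing ergodicity of these elements.
In our setting the Lyapunov exponents form a continuum, and a typical coarse Lyapunov
foliation carries no entropy. So we work with thin bands of exponents, and we test the
measure along a band by adding Gaussian noise and trying to recover it. If the measure
is not Haar, the singular elements allow us to recover the noise in thin bands. Here a
new spectral argument is needed to rule out randomly varying symmetry groups. On the
other hand, the product formula shows that entropy is shared proportionally among all
bands, so that recovery is impossible if the entropy is positive. This last step
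follows an idea of Einsiedler and Lindenstrauss \cite{EL1,EL2}, together with a form of
the product structure of Einsiedler and Katok \cite{EK}. Its arithmetic input is Yuan's
bigness theorem \cite{Y}. Gaussian smoothing has been used to study entropy and
dimension in other contexts, for example in \cite{BV,WV}.

\section{Preliminaries and Notations.}

\subsection{Algebraic $\Z^d$ Actions.}\label{actions}
Let $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$ and $\T=\R/\Z$. A countable $R$-module $M$
defines an action $\alpha$ of $\Z^d$ on $\widehat M=\operatorname{Hom}(M,\T)$ by
$(\alpha^mx)(s)=x(u^ms)$. Haar measure is denoted by $\lambda$, and $h_\mu(\Lambda)$ is
the entropy of the restriction of the action to a subgroup $\Lambda$.

We fix a prime ideal $\p\subset R$ with $\p\cap\Z=0$. Let $K$ be the field of fractions
of $R/\p$, let $V\subset(\C^*)^d$ be the zero set of $\p$, and let $r=\dim V$. The
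group $X=\widehat{R/\p}$ is connected, and it is infinite-dimensional if $r\ge1$.

By \cite{LSW}, the action dual to a finitely generated torsion module $N$ over a
Laurent polynomial ring with integer coefficients has entropy
\begin{equation}\label{lsw}
\sum_\pi \operatorname{length}(N_{(\pi)})\,\mathrm m(\pi).
\end{equation}
Here $\pi$ runs over the prime elements up to units, and $\mathrm m(\pi)\ge0$ is the
logarithmic Mahler measure. Let $\Lambda\subset\Z^d$ have rank $r+1$. If the monomials
$u^m$, $m\in\Lambda$, generate a field of transcendence degree less than $r$, then
$\alpha|_\Lambda$ has zero topological entropy on $X$. Otherwise
$h_\lambda(\Lambda)>0$, provided that $\alpha$ is mixing. Subgroups of larger rank have
zero entropy. The number $r+1$ is the {\it entropy rank}.

For $q\ge1$ put $K_q=\Q(u_1^q,\dots,u_d^q)\subset K$. We call the action on $X$
{\it totally irreducible} if $K_q=K$ for all $q$. We call $m\ne0$ {\it neutral} if
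$|z^m|=1$ for all $z\in V$. An action without neutral elements is mixing.

Let $\cT$ be the set of those $t\in(\C^*)^d$ which translate some irreducible component
of $V$ onto a component of $V$. It is finite if and only if all components have finite
stabilizers. The degree $[K:K_q]$ is the number of $t$ with $t^q=1$ and $tz\in V$, where
$z\in V$ is generic, so it is at most $|\cT|$. An infinite algebraic subgroup of
$(\C^*)^d$ has nontrivial torsion. Hence $\cT$ is finite for a totally irreducible
action.

\subsection{Lyapunov Exponents.}\label{places}
For $z\in V$ the points $s\mapsto\operatorname{Re}(c\,s(z))\bmod1$, $c\in\C$, form a
subgroup of $X$ on which $\alpha^m$ multiplies $c$ by $z^m$. Its Lyapunov exponent is
$\Log z=(\log|z_1|,\dots,\log|z_d|)$. We will use the exponents which vanish on a given
subgroup.

Let $\Lambda_0\subset\Z^d$ be a subgroup of rank $r$ such that the monomials
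corresponding to a basis are algebraically independent in $K$. They generate a Laurent
polynomial ring $A$, and $K$ has finite degree $D$ over the field of fractions of $A$.
The projection $V\to\operatorname{Hom}(\Lambda_0,\C^*)$ is a $D$-sheeted covering over
a dense Zariski open set defined over $\Q$. Let $V_0$ be the part of this covering
which lies over the compact torus $\widehat\Lambda_0$, and let $\sigma$ be the lift to
$V_0$ of the Haar measure of that torus. Thus $\sigma(V_0)=D$.

A {\it finite place} is a discrete valuation $v$ of $K$ lying over a prime element
$\pi$ of $A$. We put $\log|s|_v=-\operatorname{ord}_v(s)$, and we let $\sigma(\{v\})$
be $\mathrm m(\pi)$ times the residue degree. Let $\cP$ be the union of $V_0$ and the
set of finite places. Each $s\in K^*$ defines a function $\log|s|$ on $\cP$, which is
square integrable on $V_0$. Factoring the norm of $s$ in $A$ gives the product formula
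$\int\log|s|=0$. Here and below integrals over $\cP$ are taken with respect to
$\sigma$. We write
$$\ell_m=\log|u^m|,\qquad m\in\Z^d.$$
For $m\in\Lambda_0$ we have $\ell_m=0$. So $\Lambda_0$ consists of elements which are
singular for all these exponents at once.

\subsection{Measure--Theoretic Notations.}
By a {\it process} we mean an equivariant random variable on a probability space with
a measure--preserving action of $\Lambda_0\cong\Z^r$. We identify it with the invariant
$\sigma$-algebra which it generates. Following Pinsker \cite{P}, we define the
information rate of processes $\xi,\eta$ given $\zeta$ by
$$\I(\xi;\eta\,|\,\zeta)=\sup_P\big(h(P\,|\,\zeta)-h(P\,|\,\eta,\zeta)\big).$$
Here $P$ runs over the finite $\xi$-measurable partitions and $h$ is the conditional
$\Lambda_0$-entropy. Ordinary mutual information is denoted by $I$, and $F$ runs over
large cubes in $\Lambda_0$.

\begin{lemma}\label{rate}
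The information rate has the following properties.
\begin{enumerate}
\item It is symmetric and monotone in $\xi$ and $\eta$, it is at most the entropy of
$\eta$ given $\zeta$, and it vanishes if $\xi$ and $\eta$ are independent given
$\zeta$. Also
$\I(\xi;\eta,\eta'|\zeta)=\I(\xi;\eta|\zeta)+\I(\xi;\eta'|\eta,\zeta)$.
\item If $\eta_j\to\eta$ in probability in a Polish space, then
$\I(\xi;\eta,\zeta)\le\liminf\I(\xi;\eta_j,\zeta)$.
\item If $\xi$ and $\eta$ are random fields indexed by $\Lambda_0$, then
$\I(\xi;\eta)\le\liminf|F|^{-1}I(\xi_F;\eta_F)$. If $\xi$ is i.i.d., then
$\I(\xi;\eta)\ge I(\xi_0;\eta_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Abramov--Rokhlin formula, $\I(\xi;\eta|\zeta)$ is the supremum of
$\lim|F|^{-1}I(P^F;Q^F|\zeta)$ over finite partitions $P$ for $\xi$ and $Q$ for $\eta$.
This quantity is symmetric and increases under refinement, which gives (1). In (3) it
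suffices to take partitions depending on finitely many coordinates, and $h(P)=H(P)$ if
$P$ depends on one coordinate of an i.i.d. field. For (2) note that
$h(P|\eta,\zeta)=\inf_F|F|^{-1}H(P^F|\eta,\zeta)$ and that
$\limsup H(P^F|\eta_j,\zeta)\le H(P^F|\eta,\zeta)$.
\end{proof}

By (1) the data processing inequality holds for $\I$, conditioning on an independent
process has no effect, and $\I$ is additive over independent pairs.

We will use two standard facts. Let $\Pi$ be the Pinsker algebra of a
$\Lambda_0$-system relative to some factor. In any joining with a system of zero
entropy, the two systems are independent given $\Pi$ \cite{GTW}. A stationary Gaussian
field with singular spectral measure has zero entropy \cite{dR}.

Let $\mathcal H$ be the real Hilbert space of all $f\in L^2(V_0,\sigma)$ with
$f(\bar z)=\overline{f(z)}$. A {\it white noise} $g$ is a centered Gaussian family
$g(f)$, $f\in\mathcal H$, with covariance $\langle f,f'\rangle$. Subsets of $V_0$ and
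real functions used with it are always taken invariant under complex conjugation. Let
$r\ge1$. Split $V_0$, up to a null set, into $D$ such Borel sets which project
bijectively to $\widehat\Lambda_0$, and let $f_1,\dots,f_D$ be their indicators. The
functions $u^mf_j$, $m\in\Lambda_0$, form an orthonormal basis of $\mathcal H$. In these
coordinates $g$ is an i.i.d. field of standard Gaussian vectors in $\R^D$. For a
bounded function $a\ge0$ we write $ag$ for the process $f\mapsto g(af)$.

\begin{lemma}\label{gauss}
Let $g$ and $g'$ be independent white noises.
\begin{enumerate}
\item $\I(ag;\,ag+a'g')\le\frac12\int_{\{a>0\}}\log(1+a^2/a'^2)$.
\item Let $\sigma(W)>0$. Suppose that the variables $g(f_j1_W)$, $j\le D$, can be
estimated from a process $\eta$ with total mean square error at most
$\varepsilon\,\sigma(W)$. Then $\I(1_Wg;\eta)\ge\frac12\sigma(W)\log(1/\varepsilon)$.
\end{enumerate}
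\end{lemma}

\begin{proof}
If $a/a'$ is bounded, data processing reduces (1) to the case $a'=1$. There it follows
from Lemma \ref{rate}(3) and Szeg\H{o}'s theorem on Toeplitz determinants. In general
we replace $a'^2$ by $a'^2+a^2/j$ and use Lemma \ref{rate}(2).

In (2) we may assume that $\varepsilon<1$. Take an independent white noise on
$V_0\setminus W$, and observe it through additional white noise of variance
$\varepsilon/(1-\varepsilon)$. It is then estimated with total error
$\varepsilon(D-\sigma(W))$, and by (1) the rate of this observation is at most
$\frac12(D-\sigma(W))\log(1/\varepsilon)$. The two observations together estimate an
i.i.d. standard Gaussian field in $\R^D$ with error at most $\varepsilon D$. By Lemma
\ref{rate}(3) and Shannon's lower bound for a Gaussian vector, the sum of the two rates
is at least $\frac12D\log(1/\varepsilon)$.
\end{proof}

\section{Main Results.}

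We keep the notations of Section \ref{actions}.

\subsection{Rigidity of Invariant Measures}

\begin{theorem}\label{main}
Suppose that $1\le r\le d-2$, and that the action $\alpha$ on $X=\widehat{R/\p}$ is
totally irreducible and has no neutral elements.
\begin{enumerate}
\item Let $\mu$ be an ergodic $\alpha$-invariant probability measure. Then either
$\mu=\lambda$, or $h_\mu(\Lambda)=0$ for every subgroup $\Lambda\subset\Z^d$ of rank
$r+1$.
\item More generally, let $\Z^d$ act on a standard probability space $(Y,\nu)$, and let
$\mu$ be an ergodic invariant measure on $X\times Y$ which projects to $\nu$. Then
either $\mu=\lambda\times\nu$, or the relative entropy $h_\mu(\Lambda\,|\,Y)$ vanishes
for every $\Lambda$ of rank $r+1$.
\end{enumerate}
\end{theorem}

The proof is given in Sections \ref{proof main}--\ref{proof recover}.
\smallskip

\noindent{\bf Remark 1}. The case $r=0$ is that of tori and solenoids, treated in
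\cite{EL1,EL2}. The condition $r\le d-2$ says that $\alpha$ itself has zero entropy.
\smallskip

\noindent{\bf Remark 2}. Total irreducibility is necessary. If $K_q\ne K$, take the
Haar measure of the annihilator of $K_q\cap R/\p$ and average it over $\Z^d/q\Z^d$. The
result is ergodic, has positive entropy and differs from $\lambda$.
\smallskip

\noindent{\bf Remark 3}. A mixing action has a neutral element only if some monomial is
an algebraic number, such as $(3+4i)/5$, all of whose conjugates have modulus one. Our
proof does not cover these actions.
\smallskip

\begin{corollary}[Principal Case]\label{principal}
Let $f\in\Z[u_1^{\pm1},\dots,u_k^{\pm1}]$, $k\ge2$, be primitive and irreducible over
$\C$, and suppose that the differences of its exponents generate $\Z^k$. Let
$X_f\subset\T^{\Z^k}$ be the group of solutions of the linear recurrence defined by
$f$, and let $p\ge2$ be an integer. Let $\mu$ be a measure on $X_f$ which is invariant
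and ergodic for the semigroup generated by the shifts and by $x\mapsto px$. If the
shift action has positive entropy with respect to $\mu$, then $\mu$ is Haar.
\end{corollary}

\begin{proof}
The natural extension is the $\Z^{k+1}$-action given by $\p=(f,u_{k+1}-p)$. The variety
$V=\{f=0\}\times\{p\}$ is irreducible and has trivial stabilizer, so the action is
totally irreducible. The hypersurface $\{f=0\}$ is not a coset of a subtorus, so no
nontrivial monomial in $u_1,\dots,u_k$ has constant modulus on it. Hence there are no
neutral elements.
\end{proof}

The polynomial $f=1+u_1+u_2$ gives the example \eqref{example}. For $k=1$, $f=u_1-3$
and $p=2$ the same statement is Rudolph's theorem.

\begin{corollary}\label{structure}
Suppose that $1\le r\le d-2$, that the components of $V$ have finite stabilizers, and
that there are no neutral elements. Then there is $q\ge1$ with the following property.
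Let $M$ be a countable torsion-free $R/\p$-module, let $\mu$ be an ergodic invariant
measure on $\widehat M$, and let $\mu_1,\dots,\mu_N$ be its ergodic components for
$q\Z^d$. Then for each $i$ there is a closed subgroup $H_i\subset\widehat M$ such that:
\begin{enumerate}
\item $H_i$ is invariant under $q\Z^d$.
\item Translations by $H_i$ preserve $\mu_i$.
\item The image of $\mu_i$ in $\widehat M/H_i$ has zero entropy for every subgroup of
$q\Z^d$ of rank $r+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $q$ for which $[K:K_q]$ is maximal, and let $H_i$ be the group of all
translations preserving $\mu_i$. Its annihilator is generated by the elements $s\ne0$
of $M$ with $\widehat\mu_i(s)\ne0$. For such $s$, the $q\Z^d$-action dual to
$\Z[u_1^{\pm q},\dots,u_d^{\pm q}]\,s$ satisfies the assumptions of Theorem \ref{main}.
The image of $\mu_i$ in this factor is ergodic and is not Haar, so it has zero entropy.
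These factors generate $\widehat M/H_i$.
\end{proof}

\subsection{Rigidity of Joinings}
Corollary \ref{structure} with $M=(R/\p)^j$ applies to the ergodic $j$-fold
self-joinings of $(X,\lambda)$. For joinings with arbitrary systems we have the
following result.

\begin{corollary}
Let $\alpha$ be as in Theorem \ref{main}, and let $(Y,\nu)$ be an ergodic
$\Z^d$-system with $h_\nu(\Lambda)<h_\lambda(\Lambda)$ for some $\Lambda$ of rank
$r+1$. Then $(X,\lambda)$ and $(Y,\nu)$ are disjoint. In particular, every nontrivial
measurable factor of $(X,\lambda)$ has full entropy for all such $\Lambda$.
\end{corollary}

\begin{proof}
An ergodic joining $\mu\ne\lambda\times\nu$ would give
$h_\lambda(\Lambda)\le h_\mu(\Lambda)=h_\nu(\Lambda)$ by Theorem \ref{main}(2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof main}

\subsection{Scheme of the Proof}\label{scheme}
It suffices to prove (2). Suppose, for a contradiction, that $\mu\ne\lambda\times\nu$
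and that $h_\mu(\Lambda|Y)>0$ for some $\Lambda$ of rank $r+1$.

We lift $\mu$ to an ergodic invariant measure on $\widehat K\times Y$, for instance to
an ergodic component of the lift which is Haar on the fibers. We keep the notations
$\mu$ and $\alpha$ for this system. Let $x\in\widehat K$ be its first coordinate, and
let $\cA$ be the $\sigma$-algebra of $Y$. Write $e(t)=e^{2\pi it}$. By assumption
$\E(e(x(s))|\cA)\not\equiv0$ for some $s\ne0$. Multiplication by $s$ induces an
automorphism of $\widehat K$ which commutes with $\alpha$, so we may assume that
\begin{equation}\label{bias}
\E\big(e(x(1))\,|\,\cA\big)\not\equiv0 .
\end{equation}

We first choose a singular subgroup $\Lambda_0\subset\Lambda$ for which there is a
continuum of coarse Lyapunov exponents. We then introduce the noise along a band of
exponents and state two propositions about it. Proposition \ref{shape} uses positive
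entropy, and Proposition \ref{recover} uses \eqref{bias}. In Section \ref{end} we show
that they contradict each other.

\subsection{The singular subgroup and the bands}

\begin{lemma}\label{choice}
There are a splitting $\Lambda=\Lambda_0\oplus\Z n$, with $\Lambda_0$ as in Section
\ref{places}, and $n'\in\Z^d$ such that $\ell_{n'}/\ell_n$ has nonzero derivative at
some point of $V_0$ where $\ell_n>0$.
\end{lemma}

\begin{proof}
Let $L$ be the group of all $m$ for which $u^m$ is algebraic over $\Q$. For
$c\in\C^d$, the form $c\cdot d\log z$ vanishes on a given component of $V$ if and only
if $c\in L\otimes\C$. This follows by taking residues on a normal compactification.
Since $\cT$ is finite and $r\ge1$, no component is a coset of a subtorus. Hence
$\operatorname{rank}L\le d-r-1$.

As $\Lambda$ has positive entropy, the forms $m\cdot d\log z$, $m\in\Lambda$, span the
cotangent space on a dense Zariski open set of smooth points of $V$. There the linear
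relations among them form a line $\C\gamma(z)\subset\Lambda\otimes\C$, with $\gamma$
locally holomorphic. Let $O$ be the open set on which $\gamma(z)\cdot\Log z\ne0$.

Suppose that $O$ misses a component. Applying $\bar\partial$ to
$\gamma\cdot\Log z=0$, we see that $\bar\gamma$ is also a relation. So the line
$\C\gamma$ is real, hence constant, and hence spanned by some $m\in\Lambda\cap L$. This
$m$ spans the relations on all components. It is not neutral, so $O$ meets some
component. Thus $O$ is never empty, and it meets every component if $\Lambda\cap L=0$.

For $z\in O$ let $\Lambda_z$ be the hyperplane in $\Lambda\otimes\R$ annihilated by
$\Log z$, and let $c_1,\dots,c_r$ be a basis of it. As
$\gamma(z)\notin\Lambda_z\otimes\C$, the functions $c_i\cdot\log$ are holomorphic
coordinates near $z$. Hence $z\mapsto\Lambda_z$ is a submersion, and its fibers are
totally real of dimension $r$. Suppose that the line $\R\Log z$ has nonzero derivative
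along the fiber at some point of $O$. This is an open condition, so we can choose the
point with $\Lambda_z$ rational. Then $\Lambda_0=\Lambda\cap\Lambda_z$ has the required
property.

It remains to exclude the case when this line is locally constant on the fibers. Fix
$z\in O$, the corresponding $c_i$, and $n\in\Lambda\setminus\Lambda_z$. Near $z$, for
every $n'\in\Z^d$ the ratio $(n'\cdot\Log)/(n\cdot\Log)$ is a smooth function of the
ratios $(c_i\cdot\Log)/(n\cdot\Log)$. Subtracting its first order Taylor polynomial, we
find $c\in n'+\Lambda\otimes\R$ such that $c\cdot\Log$ and its differential vanish at
all nearby points of the fiber through $z$. The holomorphic form $c\cdot d\log$
vanishes at these points, and hence on the component $V'$ containing $z$. So
$c\in L\otimes\R$ and $c\cdot\Log=0$ on $V'$. The vectors $c$ with these two properties
therefore span $\R^d$ modulo $\Lambda\otimes\R$. Comparing dimensions, we get
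$\operatorname{rank}L=d-r-1\ge1$, $\Lambda\cap L=0$, and $|z^m|=1$ on $V'$ for all
$m\in L$. But then $O$ meets every component, and the same argument shows that the
nonzero elements of $L$ are neutral.
\end{proof}

We fix these data and put $\ell=\ell_n$. On the set $\{\ell>0\}\subset\cP$ let
$\rho=\ell_{n'}/\ell$. Call a real number {\it exceptional} if $\rho$ takes this value
at a finite place or on a subset of $V_0$ of positive measure. There are finitely many
exceptional numbers. Indeed, $\ell\ne0$ at only finitely many finite places, the
semialgebraic manifold $V_0$ has finitely many connected components, and the functions
$\ell_{n'}-a\ell$ are real analytic on it. A {\it band} is a set
$$B=\{v\in\cP:\ \ell(v)>0,\ a<\rho(v)<a'\},$$
where $a$ and $a'$ are infinite, or rational and not exceptional. Its {\it width} is
$a'-a$.

\subsection{Noise along the Lyapunov foliations}
Enumerate $K^*=\{s_1,s_2,\dots\}$ and put $w=\exp(-\sum\epsilon_j\log^2|s_j|)$ on
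$V_0$, with $\epsilon_j>0$ so small that $\log w$ is integrable. Then $w$ times any
finite product of functions $\max(|s|,|s|^{-1})$, $s\in K^*$, is bounded.

A {\it resolution} is a function $b:\cP\to(-\infty,+\infty]$ of the following kind. On
$V_0$ it is bounded below by a constant minus a finite sum of functions $|\log|s||$. At
the finite places it takes values in $\Z\cup\{+\infty\}$, and only finitely many of
them are negative. We call $b$ {\it finite} if it is finite-valued, integrable, and
zero at all but finitely many finite places. Put
$$M_b=\{s\in K:\ \log|s|_v\le b(v)\text{ at all finite places }v\}.$$
The {\it noise} $\xi_b\in\widehat K$ is the sum of a Haar distributed element of
$M_b^\perp$ and of the independent element $s\mapsto g(swe^{-b})\bmod1$, where $g$ is a
white noise. Its law is $\Lambda_0$-invariant, since $\Lambda_0$ acts isometrically at
every place. The automorphism of $\widehat K$ dual to multiplication by $s$ takes the
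law of $\xi_b$ to that of $\xi_{b-\log|s|}$. If $b$ increases to $+\infty$, then
$\xi_b\to0$ in probability.

For $b\le b'$ we define $\zeta_{b,b'}$ in the same way, with two changes. We impose the
conditions $\log|s|_v\le b(v)$ only where $b(v)<b'(v)$, and we replace $e^{-b}$ by
$(e^{-2b}-e^{-2b'})^{1/2}$. We also let $\xi_{-\infty}$ and $\zeta_{-\infty,b}$ be Haar
distributed in $\widehat K$. Noises are always taken independent of each other and of
$(x,\cA)$. Comparing Fourier transforms, we get the equalities in law
$$\xi_b=\xi_{b'}+\zeta_{b,b'},\qquad \zeta_{b,b''}=\zeta_{b,b'}+\zeta_{b',b''}.$$
Define
$$J(b,b')=\I(\zeta_{b,b'};\ x+\xi_{b'}+\zeta_{b,b'},\ \cA),\qquad
\Delta(b)=J(-\infty,b).$$
Thus $J(b,b')$ measures how much of the added noise can be seen in the sum. It plays
the role of the codimension of the conditional measures in the directions where $b<b'$.

\begin{lemma}\label{J}
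Let $b\le b'\le b''$.
\begin{enumerate}
\item $J(b,b'')=J(b,b')+J(b',b'')$. This includes the case $b=-\infty$.
\item $J(b+\ell_m,b'+\ell_m)=J(b,b')$ for all $m\in\Z^d$.
\item $J(b,b')$ does not decrease when the common value of $b$ and $b'$ on the set
$\{b=b'\}$ is increased.
\item $J(b,b')\le\int_{\{b<b'\}}(b'-b)$ if $b$ and $b'$ are finite, and also if they
differ only on $V_0$.
\item There is $C_0<\infty$ such that $\Delta(\log|s|)\le C_0$ for all $s\in K^*$.
\end{enumerate}
In particular, on finite resolutions $\Delta$ is finite, nondecreasing, and
$1$-Lipschitz for $\|\cdot\|_{L^1(\sigma)}$. All this remains true for $x=0$.
\end{lemma}

\begin{proof}
Let $\zeta=\zeta_{b,b'}$, $\zeta'=\zeta_{b',b''}$ and $y=x+\xi_{b''}+\zeta+\zeta'$.
Then
$$J(b,b'')=\I(\zeta,\zeta';y,\cA)=\I(\zeta;y,\cA)+\I(\zeta';y-\zeta,\cA\,|\,\zeta),$$
which is (1). Statement (2) follows from the invariance of $\mu$. Statement (3) is data
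processing, since $\zeta_{b,b'}$ is unchanged and an independent summand is removed
from $\xi_{b'}$. It is a version of the Kaimanovich--Vershik inequality \cite{KV}.

If $b$ and $b'$ differ only on $V_0$, then (4) follows from Lemma \ref{gauss}(1) by
data processing. Suppose that they are finite and differ only at finite places. The law
of $\xi_{b'}$ is invariant under $M_{b'}^\perp$, so the sum depends on $\zeta_{b,b'}$
only through its restriction to $M_{b'}$. Hence $J(b,b')$ is at most the
$\Lambda_0$-entropy of the dual of $M_{b'}/M_b$. By \eqref{lsw} this entropy is
$\int(b'-b)$. Together with (1) this proves (4).

For (5), data processing and multiplication by $s$ give
$\Delta(\log|s|)\le\I(\zeta;\zeta+\xi_0)$, where $\zeta$ is Haar distributed. The
module $M_0$ is the integral closure of $A$, so it lies in a free module
$Ae_1\oplus\dots\oplus Ae_D\subset K$. Restricting to this module, we bound the last
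rate by $\I(\eta;\eta+\eta')$. Here $\eta$ is an i.i.d. field uniform in $[0,1)^D$, and
$\eta'$ is the independent Gaussian field $g(u^me_jw)$. The spectral density matrix of
$\eta'$ is bounded. Its determinant is the modulus of the discriminant of the $e_j$
times the product of $w^2$ over the fiber, so it has integrable logarithm. The rate is
therefore finite by Lemma \ref{rate}(3) and Szeg\H{o}'s theorem.
\end{proof}

We regard a function on a band $B$ as a resolution by setting it equal to $+\infty$
outside $B$. Its noise then moves points only along $B$. We write $J_B$ for $J$ applied
to such resolutions.

\begin{proposition}\label{shape}
There is $\kappa>0$ such that $J_B(0,\ell)=(1-\kappa)\int_B\ell$ for every band $B$.
\end{proposition}

This is proved in Section \ref{proof shape}. By Lemma \ref{choice} there is a band
$B^*$ of positive measure whose closed interval is compact and contains no exceptional
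number. In particular $B^*\subset V_0$. Choose a compact set $U\subset B^*$ with
\begin{equation}\label{U}
\int_{B^*\setminus U}\ell\le\frac\kappa2\int_{B^*}\ell .
\end{equation}
Let $\Pi$ be the Pinsker algebra of the $\Lambda_0$-action on
$(\widehat K\times Y,\mu)$ relative to $\cA$. It contains $\cA$ and is
$\Z^d$-invariant.

Consider a band $B\subset B^*$ and a bounded function $\beta$ on $B$ which is constant
on $U\cap B$. Let $g$ be the white noise which defines $\xi_\beta$. For
$f\in\mathcal H$ put
$$\err_B(f)=g(f1_{U\cap B})-\E\big(g(f1_{U\cap B})\,|\,x+\xi_\beta,\Pi\big),$$
and let $\Err(B,\beta)=\sum_{j=1}^D\E\,\err_B(f_j)^2$.

\begin{proposition}\label{recover}
For every $\varepsilon>0$ one can divide $B^*$ into finitely many bands $B_i$, up to a
null set, and choose functions $\beta_i$ as above so that
$\sum_i\Err(B_i,\beta_i)<\varepsilon$.
\end{proposition}

This is proved in Section \ref{proof recover}.

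\subsection{End of the proof}\label{end}
For a band $B\subset B^*$ and functions $\beta\le\beta'$ on it, put
$$\delta_B(\beta,\beta')=\int_B(\beta'-\beta)-J_B(\beta,\beta').$$
By Lemma \ref{J} this quantity is nonnegative and additive, and it does not change when
$\ell$ is added to both arguments. Splitting $\delta_B(\beta,\beta'+\ell)$ first at
$\beta'$ and then at $\beta+\ell$, we get
$\delta_B(\beta,\beta+\ell)=\delta_B(\beta',\beta'+\ell)$. Hence Proposition
\ref{shape} gives $\delta_B(\beta,\beta+t\ell)=t\kappa\int_B\ell$ for every bounded
$\beta$ and every integer $t\ge1$. With $\tau=t\max_U\ell$ we obtain
\begin{equation}\label{lower}
t\kappa\int_B\ell\le\delta_B(\beta,\beta+\tau1_U)+t\int_{B\setminus U}\ell .
\end{equation}

Now let $\beta$ be constant on $W=U\cap B$, where $\sigma(W)>0$. On $W$ write
$g=(1-e^{-2\tau})^{1/2}g'+e^{-\tau}g''$ with independent white noises $g'$ and $g''$.
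The first summand produces $\zeta_{\beta,\beta+\tau1_U}$. Since $\Pi$ has zero entropy
relative to $\cA$,
$$J_B(\beta,\beta+\tau1_U)=\I(1_Wg';\,x+\xi_\beta,\cA)=\I(1_Wg';\,x+\xi_\beta,\Pi).$$
On $W$ the difference $g-g'$ is a white noise of variance at most $2e^{-2\tau}$. So the
best estimate of $1_Wg$ also estimates $1_Wg'$, with total error at most
$2\Err(B,\beta)+4e^{-2\tau}\sigma(W)$. Lemma \ref{gauss}(2) yields
$$\delta_B(\beta,\beta+\tau1_U)\le
\frac{\sigma(W)}2\log\Big(4+\frac{2e^{2\tau}\Err(B,\beta)}{\sigma(W)}\Big)
\le\sigma(W)\log2+e^{2\tau}\Err(B,\beta).$$
If $\sigma(W)=0$, the left side vanishes. We insert this bound in \eqref{lower}, sum
over the bands of Proposition \ref{recover}, and use \eqref{U}. The result is
$$\frac{t\kappa}2\int_{B^*}\ell\le D\log2+e^{2\tau}\varepsilon .$$
This is false if we take $t$ large and then $\varepsilon$ small. So the theorem follows
from the two propositions.

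\section{Entropy is shared proportionally among the bands}\label{proof shape}

Here we prove Proposition \ref{shape}. Let $\ell^+=\max(\ell,0)$, and define $\kappa$
by
$$\liminf_{N\to\infty}\frac1N\Delta(N\ell^+)=(1-\kappa)\int\ell^+ .$$
We show that $\kappa>0$, and then we bound $J_B(0,\ell)$ from both sides.

\subsection{\it Step 1}
We prove that $\kappa>0$. Let $b\ge0$ be a finite resolution, and let $\zeta$ be Haar
distributed. Then $\zeta+x$ is also Haar distributed and independent of $(x,\cA)$. By
the chain rule and Lemma \ref{J} for $x=0$,
\begin{equation}\label{sum}
\Delta(b)+\I(x;x+\xi_b\,|\,\cA)=\I(\zeta,x;\ \zeta+x+\xi_b\,|\,\cA)
=\I(\zeta;\zeta+\xi_b)\le C_0+\int b .
\end{equation}
Take a finite partition $P$ of $\widehat K$ whose $\Lambda$-entropy relative to $\cA$
is $h_0>0$. Choose a finite resolution $c\ge0$ so large that $H(P|x+\xi_c)<h_0/2$, and
let $b=c+N\ell^+$. For $0\le j<N$ we have $b-j\ell\ge c$, and therefore
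$H(\alpha^{-jn}P\,|\,x+\xi_b)<h_0/2$. On the other hand, the join of these $N$
partitions has $\Lambda_0$-entropy at least $Nh_0$ relative to $\cA$. Hence
$\I(x;x+\xi_b|\cA)\ge Nh_0/2$, and \eqref{sum} gives $\kappa\int\ell^+\ge h_0/2$.

\subsection{\it Step 2}
We prove that for every band $B$
\begin{equation}\label{ge}
J_B(0,\ell)\ge(1-\kappa)\int_B\ell .
\end{equation}
Let $\cL$ be the set of functions $\max_{m\in P}\ell_m-\max_{m\in Q}\ell_m$, where $P$
and $Q$ are finite nonempty subsets of $\Z^d$. It is a group closed under maxima and
minima. The next lemma is a converse to the product formula.

\begin{lemma}\label{dirichlet}
If $b\in\cL$ and $\int b>0$, then $\log|s|\le jb$ on $\cP$ for some $s\in K^*$ and some
integer $j\ge1$.
\end{lemma}

\begin{proof}
We use Yuan's theorem \cite{Y} in the following form. Let $\bar L$ and $\bar M$ be nef
hermitian line bundles on a projective arithmetic variety of dimension $r+1$. If
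$\bar L^{r+1}>(r+1)\bar L^r\bar M$, then a positive multiple of $\bar L-\bar M$ has a
nonzero section of supremum norm at most $1$.

Let $b$ be given by the sets $P$ and $Q$, and let $S$ be the set of vertices of the
cube spanned by a basis of $\Lambda_0$. Choose a normal projective model of $K$ over
$\Z$ on which the monomials of each of these three sets define a morphism to a
projective space. Pulling back $\mathcal O(1)$ with the metric given by the maximum
norm, we get nef hermitian line bundles $\bar L_P$, $\bar L_Q$ and $\bar L_S$. The
integral formula for Moriwaki's height \cite{M,BPS} reads
$$\bar L_P\cdot\bar L_S^{\,r}=r!\int\max_{m\in P}\ell_m ,$$
and likewise with $Q$ or $S$ in place of $P$. In particular $\bar L_S^{\,r+1}=0$. For
$\bar L=\bar L_P+N\bar L_S$ and $\bar M=\bar L_Q$ we obtain
$$\bar L^{r+1}-(r+1)\bar L^r\bar M=(r+1)!\,N^r\int b+O(N^{r-1}),$$
which is positive for large $N$. A small section of $j(\bar L-\bar M)$ is an element
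$s\in K^*$ with $\log|s|\le j(b+N\max_{m\in S}\ell_m)=jb$ on $\cP$.
\end{proof}

To prove \eqref{ge} we may assume that $\int_B\ell>0$. Take positive integers $N$ and
$T$ with $T\int_B\ell>N\int\ell^+$, and put $b=N\ell^+-T\ell1_B$, so that $\int b<0$.
For $q>0$ we have
$$\ell\,1_{\{\ell>0,\ \rho>p/q\}}=\lim_{i\to\infty}\min\big(\ell^+,\,i\ell_{qn'-pn}^+\big)$$
in $L^1$. So for every $\varepsilon>0$ there is $\tilde b\in\cL$ with
$\|b-\tilde b\|_1<\varepsilon$ and $\int\tilde b<0$. Lemma \ref{dirichlet}, applied to
$-\tilde b$, gives $j$ and $s$ with $j\tilde b\le\log|s|$. By Lemma \ref{J},
$\Delta(ib)\le C_0+i\varepsilon$ for all positive multiples $i$ of $j$.

We pass from $ib$ to $iN\ell^+$ in $iT$ steps, adding $\ell1_B$ at each step. On $B$
the resolution is always an integer multiple of $\ell$. By Lemma \ref{J}(2) and (3),
each step increases $\Delta$ by at most $J_B(0,\ell)$. Hence
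$$\Delta(iN\ell^+)\le C_0+i\varepsilon+iT\,J_B(0,\ell).$$
Letting $i\to\infty$ and then $\varepsilon\to0$, we get
$(1-\kappa)N\int\ell^+\le T\,J_B(0,\ell)$. Now we let $T/N$ decrease to
$\int\ell^+/\int_B\ell$ and obtain \eqref{ge}.

\subsection{\it Step 3}
Let $a_1<\dots<a_{p-1}$ be nonexceptional rational numbers, and let $B_1,\dots,B_p$ be
the consecutive bands into which they cut $\{\ell>0\}$. We prove that
\begin{equation}\label{le}
\sum_iJ_{B_i}(0,\ell)\le(1-\kappa)\int\ell^+ .
\end{equation}
Every band occurs in such a division. So \eqref{le} forces equality in \eqref{ge} and
completes the proof of Proposition \ref{shape}.

Let $q>0$ be a common denominator of the $a_j$. Put $m_i=\sum_{j<i}q(n'-a_jn)$ and
$\psi=\max_i\ell_{m_i}$. On $\{\ell>0\}$ we have
$\ell_{m_i}=q\ell\sum_{j<i}(\rho-a_j)$. Hence $\psi-\ell_{m_i}$ vanishes on $B_i$ and
is positive on the other bands. Let $c_k\ge0$ be finite resolutions which vanish on
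$\{\ell>0\}$ and increase to $+\infty$ on $\{\ell\le0\}$. Then
$$c_{k,i}=k(\psi-\ell_{m_i})+c_k$$
vanishes on $B_i$ and increases to $+\infty$ outside $B_i$. By Lemmas \ref{rate}(2) and
\ref{J}(3),
\begin{equation}\label{limit}
\lim_{k\to\infty}J(c_{k,i},\,c_{k,i}+\ell1_{B_i})=J_{B_i}(0,\ell).
\end{equation}

Fix $k$. Starting from $k\psi+c_k$, add $\ell1_{B_1},\dots,\ell1_{B_p}$ in turn, and
repeat this $N$ times. Consider the resolution to which $\ell1_{B_i}$ is added after
$t$ complete rounds. When we subtract $k\ell_{m_i}+t\ell$ from it, the result vanishes
on $B_i$ and is at least $c_{k,i}$ elsewhere. So Lemma \ref{J}(1)--(3) gives
$$\Delta(k\psi+c_k+N\ell^+)\ge N\sum_iJ(c_{k,i},\,c_{k,i}+\ell1_{B_i}).$$
The left side differs from $\Delta(N\ell^+)$ by an amount bounded independently of
$N$. Dividing by $N$ and using \eqref{limit}, we obtain \eqref{le}.

\section{The noise in thin bands can be recovered}\label{proof recover}

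Here we prove Proposition \ref{recover}. For $m\in\Z^d$ let
$$\varphi_m=\E\big(e(x(u^m))\,|\,\Pi\big),\qquad E_m=\{\varphi_m\ne0\}.$$
Then $E_m=\alpha^{-m}E_0$, and $\mu(E_0)>0$ by \eqref{bias}. For a point
$\omega\in\widehat K\times Y$ put $S(\omega)=\{m:\omega\in E_m\}$. By ergodicity this
set has positive density for almost every $\omega$. We first recover the noise at the
monomials $u^m$ with $m\in S(\omega)$. We then show that these monomials suffice.

\subsection{\it Step 1}
This is where we use the argument of \cite{KS,KaS} with singular elements. Let
$\theta>0$, and let $B\subset B^*$ be a band with $\sigma_B=\sigma(U\cap B)>0$. Define
$\beta_{B,\theta}$ by $e^{-2\beta_{B,\theta}}=\theta^2/\sigma_B$ on $U\cap B$, and let
$e^{-\beta_{B,\theta}}$ be the width of $B$ on $B\setminus U$.

\begin{lemma}\label{thin}
For every $m\in\Z^d$ there is a constant $C_m$ with the following property. For every
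$\theta>0$ and every such band $B$ whose width is small enough, depending on $m$ and
$\theta$, the error for $\beta_{B,\theta}$ satisfies
$$\E\big(1_{E_m}\err_B(wu^m)^2\big)\le C_m\,\theta^2\sigma_B .$$
\end{lemma}

\begin{proof}
Write $\beta=\beta_{B,\theta}$. Consider the real Gaussian field
$Z_i=g(u^{m+i}we^{-\beta})$, $i\in\Lambda_0$, which lifts the values
$\xi_\beta(u^{m+i})$. As the width of $B$ tends to zero,
\begin{equation}\label{Z}
Z_0=\theta\sigma_B^{-1/2}g(wu^m1_{U\cap B})+o(1)\quad\text{in }L^2 .
\end{equation}
In particular $\E Z_0^2\le c^2\theta^2+o(1)$, where $c=\sup|wu^m|$. Take the relatively
independent joining of two copies of $(\omega,g)$ over the factor generated by
$x+\xi_\beta$ and $\Pi$, and mark the second copy with primes. This joining is
$\Lambda_0$-invariant, the two copies of $\Pi$ coincide in it, and
\begin{equation}\label{same}
x(u^m)+Z_0=x'(u^m)+Z_0'\pmod1 .
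\end{equation}
By \eqref{Z},
\begin{equation}\label{replica}
\E\big(1_{E_m}(Z_0-Z_0')^2\big)
=2\theta^2\sigma_B^{-1}\,\E\big(1_{E_m}\err_B(wu^m)^2\big)+o(1).
\end{equation}

Take any sequence of bands whose widths tend to zero. Passing to a subsequence, we may
assume that their intervals converge to a point $a$, and that the laws of
$(\omega,\omega',Z,Z')$ converge weakly. Here we use a compact model of $Y$. The laws
of $\omega$ and $\omega'$ are fixed, so the convergence extends to test functions
involving bounded measurable functions of $\omega$ and of $\omega'$. Thus the two
copies of $\Pi$ coincide in the limit, and \eqref{same} still holds.

The limits of $Z$ and $Z'$ are stationary Gaussian fields. Their spectral measures are
supported on the projection of $U\cap\{\rho=a\}$ to $\widehat\Lambda_0$. This is a null
set, since $a$ is not exceptional. So the pair $(Z,Z')$ has zero entropy. Given $\Pi$,
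it is therefore independent of $\omega$, and also independent of $\omega'$. We
exponentiate \eqref{same} and take the conditional expectation given $(\Pi,Z,Z')$. This
gives
$$\varphi_m\,e(Z_0)=\varphi_m\,e(Z_0').$$
Hence $Z_0-Z_0'$ is an integer on $E_m$, and in the limit
$$\E\big(1_{E_m}(Z_0-Z_0')^2\big)\le\E(Z_0-Z_0')^4\le48c^4\theta^4 .$$
The fourth moments are bounded along the sequence, so the left side of \eqref{replica}
converges to its value in the limit. The lemma follows with $C_m=25c^4$.
\end{proof}

\subsection{\it Step 2}
This step excludes symmetry groups which vary with the Pinsker component, such as those
in Remark 2.

\begin{lemma}\label{dense}
For almost every $\omega$ the functions $wu^m$, $m\in S(\omega)$, span a dense subspace
of $L^2(U,\sigma)$.
\end{lemma}

\begin{proof}
Let $N_\omega$ be their closed complex span, and let $P_\omega$ be the orthogonal
projection onto it. Since $S(\alpha^m\omega)=S(\omega)-m$, we have
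\begin{equation}\label{equiv}
N_{\alpha^m\omega}=u^{-m}N_\omega,\qquad m\in\Z^d .
\end{equation}
On $L^2(U)$ the multiplications by $u^m$ are bounded and invertible, and they are
unitary for $m\in\Lambda_0$. Let $\cM$ be the algebra of bounded measurable fields $T$
of operators on $L^2(U)$ such that $T_{\alpha^m\omega}=u^{-m}T_\omega u^m$ for
$m\in\Lambda_0$. It is a corner of the algebra of $D\times D$ matrices over
$L^\infty(\mu)\rtimes\Lambda_0$, with the finite faithful trace
$$\operatorname{tr}T=\int\sum_j\langle T_\omega f_j1_U,\,f_j1_U\rangle\,d\mu(\omega).$$
It contains $P$ and $L^\infty(U)$. For $m\in\Z^d$ the formula
$(\vartheta_mT)_\omega=T_{\alpha^m\omega}$ defines an automorphism of $\cM$ which
preserves the trace and fixes $L^\infty(U)$ pointwise.

We first show that $P$ commutes with $|u|$ for every monomial $u=u^m$. By
\eqref{equiv}, the partial isometry in the polar decomposition of $uP$ goes from $P$ to
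$P'=\vartheta_{-m}P$, and $u^2P=(uP')(uP)$. The Fuglede--Kadison determinant
$\det=\exp\operatorname{tr}\log|\cdot|$ is multiplicative \cite{FK}. Taking it in the
corners $P\cM P$ and $P'\cM P'$, we get
$$\det(P|u|^4P)=\det(P'|u|^2P')\,\det(P|u|^2P)=\det\big((P|u|^2P)^2\big).$$
On the other hand,
$$P|u|^4P=(P|u|^2P)^2+P|u|^2(1-P)|u|^2P.$$
The determinant is strictly increasing on positive invertible operators, so the last
term vanishes. This proves the claim. Since $u^m/|u^m|$ is unitary, \eqref{equiv} now
gives
\begin{equation}\label{inter}
u^m\,\vartheta_m(P)=P\,u^m,\qquad m\in\Z^d .
\end{equation}

On $L^2(\cM,\operatorname{tr})$, the left multiplications by continuous functions on
$U$, the right multiplications, and the $\vartheta_m$ are commuting normal operators.
Consider the joint spectral measure of the vector $P$. It is a measure on triples
$(z,z',t)\in U\times U\times(S^1)^d$, and by \eqref{inter} it is carried by the set
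where $z'=tz$.

The map $T\mapsto(T_\omega f_j1_U)_j$ embeds $L^2(\cM,\operatorname{tr})$ isometrically
in $L^2(\mu)\otimes L^2(U)^D$. There the $\vartheta_m$ act on the first factor and the
left multiplications on the second. So the distribution of $(z,t)$ is absolutely
continuous with respect to the product of $\sigma$ and some measure on $(S^1)^d$. If
$t\notin\cT$, then $\{z\in V:tz\in V\}$ has dimension less than $r$, and hence meets
$V_0$ in a $\sigma$-null set. By Fubini's theorem the spectral measure is carried by
the set where $t\in\cT$. As $\cT$ is finite, $P$ is a finite sum of eigenvectors of
$\vartheta$. Each of them is a linear combination of the $\vartheta_mP$, so it lies in
$\cM$.

It follows that for almost every $\omega$ the function
$$m\mapsto\langle(1-P_{\alpha^m\omega})w,\,w\rangle$$
is a trigonometric polynomial on $\Z^d$. By \eqref{equiv} it vanishes exactly when
$wu^m\in N_\omega$. In particular it vanishes on $S(\omega)$, which has positive
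density. This polynomial is the restriction of a real analytic function on a compact
abelian Lie group in which $\Z^d$ is equidistributed. The zero set of that function has
positive measure, so it contains a connected component. Hence there are $m_0$ and $q$
such that $wu^{m_0+qm}\in N_\omega$ for all $m\in\Z^d$.

The ring $R/\p$ is a finite module over the subring generated by the $u^{qm}$. By total
irreducibility the two rings have the same field of fractions. So $N_\omega$ contains
$ws\cdot R/\p$ for some $s\in K^*$. The closed span of this set is invariant under
$L^\infty(\widehat\Lambda_0)$. It contains $w$ times a basis of $K$ over the field of
fractions of $A$, and the values of such a basis span $\C^D$ in almost every fiber.
Therefore $N_\omega=L^2(U)$.
\end{proof}

\subsection{\it Step 3}
Let $\varepsilon>0$. For a finite set $F\subset\Z^d$, project $f_j1_U$ onto the span of
the functions $wu^m$ with $m\in S(\omega)\cap F$. By Lemma \ref{dense}, for large $F$
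this gives decompositions on $U$
$$f_j=\sum_{m\in F}c_{j,m}(\omega)\,wu^m+R_j(\omega),\qquad
\sum_j\E\|R_j\|^2<\varepsilon/4 .$$
The coefficients $c_{j,m}$ are real and vanish outside $E_m$. Both $c_{j,m}$ and $R_j$
are $\Pi$-measurable and take finitely many values.

Divide $B^*$ into bands $B_i$ of small width and take $\beta_i=\beta_{B_i,\theta}$.
Bands with $\sigma_{B_i}=0$ have zero error and can be ignored. The error $\err_{B_i}$
is linear, also for $\Pi$-measurable coefficients. Since $g$ is independent of $\Pi$,
we have $\E\,\err_{B_i}(R_j)^2\le\E\|R_j1_{B_i}\|^2$. By Lemma \ref{thin}, once the
widths are small enough,
$$\sum_i\Err(B_i,\beta_i)\le2\sum_j\E\|R_j\|^2+C\theta^2\sum_i\sigma_{B_i}
<\frac\varepsilon2+CD\,\theta^2 .$$
The constant $C$ depends on $F$ and on the coefficients, but not on $\theta$ or on the
bands. So we first choose $\theta$ with $CD\theta^2<\varepsilon/2$, and then we choose
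the bands. This proves Proposition \ref{recover}, and with it Theorem \ref{main}.

\begin{thebibliography}{ELMW}

\bibitem[B]{B} S. Bhattacharya, {\it Isomorphism rigidity of commuting automorphisms},
Trans. Amer. Math. Soc. 360 (2008), 6319--6329.

\bibitem[BV]{BV} E. Breuillard, P. Varj\'u, {\it Entropy of Bernoulli convolutions and
uniform exponential growth of linear groups}, J. Anal. Math. 140 (2020).

\bibitem[BPS]{BPS} J. I. Burgos Gil, P. Philippon, M. Sombra, {\it Height of varieties
over finitely generated fields}, Kyoto J. Math. 56 (2016).

\bibitem[dR]{dR} T. de la Rue, {\it Entropie d'un syst\`eme dynamique gaussien: cas
d'une action de $\Z^d$}, C. R. Acad. Sci. Paris 317 (1993).

\bibitem[E]{E} M. Einsiedler, {\it Isomorphism and measure rigidity for algebraic
actions on zero-dimensional groups}, Monatsh. Math. 144 (2005), 39--69.

\bibitem[EK]{EK} M. Einsiedler, A. Katok, {\it Invariant measures on $G/\Gamma$ for
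split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem[ELMW]{ELMW} M. Einsiedler, D. Lind, R. Miles, T. Ward, {\it Expansive
subdynamics for algebraic $\Z^d$-actions}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[EL1]{EL1} M. Einsiedler, E. Lindenstrauss, {\it Rigidity properties of
$\Z^d$-actions on tori and solenoids}, Electron. Res. Announc. Amer. Math. Soc. 9
(2003).

\bibitem[EL2]{EL2} M. Einsiedler, E. Lindenstrauss, {\it Rigidity properties for
commuting automorphisms on tori and solenoids}, Ergodic Theory Dynam. Systems 42
(2022); arXiv:2101.11120.

\bibitem[EW1]{EW1} M. Einsiedler, T. Ward, {\it Isomorphism rigidity in entropy rank
two}, Israel J. Math. 147 (2005); arXiv:math/0309161.

\bibitem[EW2]{EW2} M. Einsiedler, T. Ward, {\it Entropy geometry and disjointness for
zero-dimensional algebraic actions}, J. Reine Angew. Math. 584 (2005), 195--214.

\bibitem[FK]{FK} B. Fuglede, R. Kadison, {\it Determinant theory in finite factors},
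Ann. of Math. 55 (1952).

\bibitem[GTW]{GTW} E. Glasner, J.-P. Thouvenot, B. Weiss, {\it Entropy theory without a
past}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[J]{J} A. Johnson, {\it Measures on the circle invariant under multiplication
by a nonlacunary subsemigroup of the integers}, Israel J. Math. 77 (1992).

\bibitem[KV]{KV} V. Kaimanovich, A. Vershik, {\it Random walks on discrete groups:
boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[KaS]{KaS} B. Kalinin, R. Spatzier, {\it Rigidity of the measurable structure
for algebraic actions of higher-rank abelian groups}, Ergodic Theory Dynam. Systems 25
(2005); arXiv:math/0207137.

\bibitem[KS]{KS} A. Katok, R. Spatzier, {\it Invariant measures for higher-rank
hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996), 751--778;
corrections, 18 (1998).

\bibitem[LSW]{LSW} D. Lind, K. Schmidt, T. Ward, {\it Mahler measure and entropy for
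commuting automorphisms of compact groups}, Invent. Math. 101 (1990).

\bibitem[M]{M} A. Moriwaki, {\it Arithmetic height functions over finitely generated
fields}, Invent. Math. 140 (2000).

\bibitem[P]{P} M. Pinsker, {\it Information and information stability of random
variables and processes}, Holden-Day, 1964.

\bibitem[R]{R} D. Rudolph, {\it $\times2$ and $\times3$ invariant measures and
entropy}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem[S]{S} K. Schmidt, {\it Dynamical systems of algebraic origin}, Birkh\"auser,
1995.

\bibitem[WV]{WV} Y. Wu, S. Verd\'u, {\it MMSE dimension}, IEEE Trans. Inform. Theory 57
(2011).

\bibitem[Y]{Y} X. Yuan, {\it Big line bundles over arithmetic varieties}, Invent. Math.
173 (2008).

\end{thebibliography}

\end{document}
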